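# Weyl's law with sharp remainder on convex domains under a lower Ricci curvature bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buser, and Hassannezhad, Kokarev and Polterovich, bounded the eigenvalue counting function of a closed manifold or a smooth convex domain by a multiple of the Weyl term plus a geometric constant. We replace these bounds by Weyl's law itself, with a uniform remainder of the optimal order $\lambda^{(n-1)/2}$. Only a lower Ricci bound is imposed on the curvature, and the boundary need not be smooth. In particular, Courant's logarithm can be removed for every bounded convex domain in $\mathbb R^n$, for both Dirichlet and Neumann conditions.

## 1. Results

Let $(M,g)$ be a complete smooth Riemannian manifold of dimension $n\ge2$. Let $\Omega\subset M$ be a precompact Lipschitz domain which is *convex*: minimizing geodesics between its points stay in it. The case of a closed manifold $\Omega=M$ is allowed. Let $\lambda_0\le\lambda_1\le\cdots$ be the Neumann or the Dirichlet eigenvalues. Put $N(\lambda)=\#\{k:\lambda_k<\lambda\}$ and $L_n=(2\pi)^{-n}\omega_n$, where $\omega_n$ is the volume of the Euclidean unit ball.

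### Previous results

Suppose that $\mathrm{Ric}\ge-(n-1)\kappa$ and that $\partial\Omega$ is smooth. Put
$$r_*=\min\{\kappa^{-1/2},\mathrm{inj}(\Omega),\mathrm{rad}(\Omega)\},$$
where $\mathrm{inj}(\Omega)$ is the infimum over $\Omega$ of the injectivity radius of $M$, and $\mathrm{rad}(\Omega)$ is the maximal radius of an interior rolling ball. Extending Buser's theorem for closed manifolds [Bu], Hassannezhad, Kokarev and Polterovich [HKP, Theorem 1.2.6] proved
$$N(\lambda)\le C_n|\Omega|(\lambda^{n/2}+r_*^{-n}).\tag{1}$$
They deduced the multiplicity bound $m_k\le C_n(k+|\Omega|r_*^{-n})$. Their Open Problem 2 asks whether, on closed manifolds, the linear growth in $k$ can be improved to $k^{1-1/n}$.

The strongest related results I know are the following.

* Chitour, Prandi and Rizzi [CPR] obtained the correct leading constant on manifolds with smooth convex boundary. They assume a two-sided sectional curvature bound, and their relative error is of order $1/\log\lambda$. Donnelly [Do] proved uniform sup-norm and multiplicity bounds of sharp order on closed manifolds, also under two-sided sectional curvature bounds.
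* The remainder $O(\lambda^{(n-1)/2})$ is classical for a fixed smooth manifold [Av, Hö, Se]. See [BI] for $C^1$-Dini boundaries.
* For general Lipschitz, or convex, Euclidean domains the known remainder is $O(\lambda^{(n-1)/2}\log\lambda)$ [Co, NS, JL]. Frank and Larson [FL] removed the logarithm for Riesz means of every positive order, which excludes $N$ itself. For simply connected planar domains, the Dirichlet Pólya inequality of Tang and Wang [TW] gives a one-sided bound.

### New results

Call $\Omega$ *$(r,\theta)$-admissible* if

1. $\mathrm{Ric}\ge-(n-1)r^{-2}$ on $M$;
2. $\mathrm{inj}(x)\ge r$ whenever $\mathrm{dist}(x,\Omega)<r$;
3. for $x\in\overline\Omega$ and $0<t\le r$, the set $\Omega\cap B(x,t)$ contains a ball of radius $\theta t$.

Condition 3 permits corners and edges. It holds with $\theta=1$ if $\Omega=M$, and with $\theta=1/2$ if $r\le\mathrm{rad}(\Omega)$. A bounded convex Euclidean domain is admissible with $r$ its inradius and $\theta=r/\mathrm{diam}\,\Omega$.

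**Theorem A.** *If $\Omega$ is $(r,\theta)$-admissible, then for either boundary condition and all $\lambda\ge0$,*
$$\bigl|N(\lambda)-L_n|\Omega|\lambda^{n/2}\bigr|\le C(n,\theta)\,\frac{|\Omega|}{r}\Bigl(\sqrt\lambda+\frac1r\Bigr)^{n-1}.$$

Round spheres, and boxes $(0,r)\times(0,L)^{n-1}$ with $L\ge r$, show that the right side is optimal up to the constant.

**Corollary B.** *Under the same assumptions, with $\mathcal V=|\Omega|r^{-n}$, for all $k\ge0$,*
$$\Bigl|\sqrt{\lambda_k}-\Bigl(\frac{k}{L_n|\Omega|}\Bigr)^{1/n}\Bigr|\le\frac{C(n,\theta)}r,\qquad m_k\le C(n,\theta)\bigl(\mathcal V^{1/n}k^{1-1/n}+\mathcal V\bigr).$$

This gives the growth rate asked for in Open Problem 2, which is attained on spheres. I do not know whether the factor $\mathcal V^{1/n}$ is needed for connected manifolds. It is needed for disjoint unions of equal spheres.

For closed manifolds, the hypotheses of Theorem A are exactly Buser's. For domains, condition 3 is weaker than the rolling ball condition, but condition 2 concerns a neighbourhood of $\Omega$. Under exactly the hypotheses of (1) we prove the following, which still contains (1).

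**Theorem C.** *Under the hypotheses of (1), for either boundary condition,*
$$\bigl|N(\lambda)-L_n|\Omega|\lambda^{n/2}\bigr|\le C_n\frac{|\Omega|}{r_*}\Bigl(\sqrt\lambda+\frac1{r_*}\Bigr)^{n-1}\log(2+r_*\sqrt\lambda).$$

Both theorems use a pointwise law. Call $x$ *$R$-regular* if $\mathrm{Ric}\ge-(n-1)R^{-2}$ on $M$ and $\mathrm{inj}\ge R$ on $B(x,R)$. For a Laplacian $H\ge0$ with real orthonormal eigenfunctions $\phi_j$ and eigenvalues $\mu_j^2$, put $e(x,\mu)=\sum_{\mu_j<\mu}\phi_j(x)^2$.

**Theorem D.** *Let $x$ be $R$-regular. Let $H$ be the Dirichlet Laplacian of a precompact open set $U\supset B(x,R)$, or its Neumann Laplacian if $U$ is Lipschitz. Then for all $\mu\geq0$,*
$$|e(x,\mu)-L_n\mu^n|\le C_nR^{-1}(\mu+R^{-1})^{n-1}.$$

Integrating Theorem D up to the boundary produces a logarithm. Section 4 removes it for the Dirichlet problem, using the fact that a convex boundary is almost invariant under dilations about most of its points. Section 5 reduces the Neumann problem to the Dirichlet problem by a Carleman estimate.

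Constants $C,c>0$ depend only on $n$ and $\theta$ unless indicated otherwise.

## 2. Geometry

The first lemma is in the spirit of [AC] and of the Riccati estimates of Brocks and Dai–Wei (see [DW]).

**Lemma 1.** *Let $x$ be $1$-regular, $t=\mathrm{dist}(x,\cdot)$ and $b=\Delta t-(n-1)/t$. There is $c_0=c_0(n)>0$ such that along every unit speed geodesic $\gamma$ from $x$,*
$$\int_0^{c_0}|\mathrm{Ric}(\dot\gamma,\dot\gamma)|\,dt+\sup_{0<t\le c_0}|b|+\int_0^{c_0}|b|\,\frac{dt}t\le C.$$
*In particular $d\mathrm{vol}=(1+O(t))\,t^{n-1}dt\,d\omega$ for $t\le c_0$.*

*Proof.* Work in a parallel frame of $\dot\gamma^\perp$. The Hessian $U(t)$ of the distance from $\gamma(-1/2)$ is smooth for $|t|<1/2$, and
$$(\mathrm{tr}\,U)'+|U|^2+\mathrm{Ric}(\dot\gamma,\dot\gamma)=0.$$
Thus $u=\mathrm{tr}\,U$ satisfies $u'+u^2/(n-1)\le n-1$. Since $u$ does not blow up on $(-1/2,1/2)$, we have $|u|\le C$ on $[0,1/4]$. Integrating and using the lower Ricci bound gives
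$$\int_0^{1/4}\bigl(|U|^2+|\mathrm{Ric}(\dot\gamma,\dot\gamma)|\bigr)\le C.$$

Solve $Y'=UY$, $Y(0)=I$. Then $|Y-I|\le C\int_0^t|U|\le C\sqrt t$. The Jacobi tensor with $J(0)=0$ and $J'(0)=I$ is $J=Y\int_0^t(Y^TY)^{-1}$. Hence
$$\mathrm{Hess}\,t=J'J^{-1}=U+(Y^T)^{-1}\Bigl(\int_0^t(Y^TY)^{-1}\Bigr)^{-1}Y^{-1}.$$
So $B=\mathrm{Hess}\,t-I/t$ satisfies $|B|\le|U|+Ct^{-1}\int_0^t|U|$ for $t\le c_0$. Hardy's inequality gives $\int_0^{c_0}|B|^2\le C$. The traced Riccati equation for $\mathrm{Hess}\,t$ integrates to
$$b(t)=-t^{-2}\int_0^ts^2\bigl(|B|^2+\mathrm{Ric}(\dot\gamma,\dot\gamma)\bigr)ds,$$
which gives both bounds on $b$. Finally, $b$ is the radial logarithmic derivative of the volume density relative to $t^{n-1}dt\,d\omega$. ∎

**Lemma 2.** *A $1$-regular point is the centre of a harmonic coordinate ball of radius $c$ on which $|g_{ij}-\delta_{ij}|\le1/100$ (in matrix norm) and $|\partial g_{ij}|\le C$.*

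*Proof.* We use the Anderson–Cheeger theorem [AC] in its local form [He, Theorem 1.2]. For each $\varepsilon>0$ it gives a harmonic chart on $\{|y|<2a\}$, with $a=a(n,\varepsilon)\le\varepsilon$, in which $|g-\delta|\le\varepsilon$. Let $\varepsilon\ll\eta\ll1$. It suffices to show that
$$\max_{|y|\le a}(a-|y|)|\partial g(y)|<4\eta.$$

Suppose not. Centre the coordinates at a maximum point $y_0$, and take $\eta/|\partial g(y_0)|$ as the unit of length. Then $|\partial g(0)|=\eta$, we have $|\partial g|\le2\eta$ on $\{|y|\le2\}$, and the origin is $\varepsilon^{-1}$-regular. Put
$$I=\int_{|y|<1}|\mathrm{Ric}|\,|y|^{1-n}d\mathrm{vol},\qquad \mathbf e=y/|y|.$$
Unit speed geodesics have coordinate acceleration $O(\eta)$, so $\nabla\mathrm{dist}(0,\cdot)=\mathbf e+O(\eta)$. Lemma 1, rescaled and integrated in polar coordinates, gives
$$\int_{|y|<1}|\mathrm{Ric}(\mathbf e,\mathbf e)|\,|y|^{1-n}\le C\varepsilon+C\eta I.$$

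Test the Bianchi identity $\mathrm{div}(\mathrm{Ric}-\frac12\mathrm{Scal}\,g)=0$ with $X=f(|y|)\mathbf e$, where $f(t)=t^{2-n}(1-t)_+$. There is no boundary term at the origin, because $|X|\le|y|^{2-n}$. For $t=|y|<1$ we have $f'+(n-3)f/t=-t^{1-n}$, so
$$\langle\mathrm{Ric}-\tfrac12\mathrm{Scal}\,g,\nabla X\rangle=(f'-f/t)\mathrm{Ric}(\mathbf e,\mathbf e)+\tfrac12t^{1-n}\mathrm{Scal}+O(\eta t^{1-n}|\mathrm{Ric}|).$$
The left side has integral zero. Therefore $\int_{|y|<1}\mathrm{Scal}\,|y|^{1-n}\le C\varepsilon+C\eta I$. Since $|\mathrm{Ric}|\le\mathrm{Scal}+C\varepsilon^2$, we get $I\le C\varepsilon$ when $\eta$ is small.

For uniformly elliptic operators with Lipschitz coefficients, the gradient of the Green function is $O(|x-y|^{1-n})$ ([GW]; for $n=2$ add a dummy variable). Hence
$$|\partial u(0)|\le C\sup_{|y|<1}|u|+C\int_{|y|<1}|\Delta u|\,|y|^{1-n}.$$
In harmonic coordinates, Bochner's formula gives $|\Delta g^{ij}|\le C(|\partial g|^2+|\mathrm{Ric}|)$. Taking $u=g^{ij}-\delta^{ij}$ yields $\eta\le C(\varepsilon+\eta^2)$. This is false if first $\eta$ and then $\varepsilon$ are chosen small. ∎

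For the rest of this section, $\Omega$ is $(1,\theta)$-admissible, $\partial\Omega\ne\emptyset$, and $V=|\Omega|$.

**Lemma 3.** *There is a smooth function $\rho\asymp\min\{1,\mathrm{dist}(\cdot,\partial\Omega)\}$ on $\Omega$ such that*
$$|\nabla\rho|\le C,\qquad -C\rho^{-1}g\le\mathrm{Hess}\,\rho\le Cg,\qquad|\nabla\Delta\rho|\le C\rho^{-2},\tag{2}$$
*and $|\nabla\rho|\ge c$ where $\rho\le c$. Each $p\in\partial\Omega$ is the centre of a cylinder of size at least $c$, in a chart from Lemma 2, on which $\partial_n\rho\ge c$. For $0\le h\le h_0(n,\theta)$, the set $\{\rho>h\}$ is given in this cylinder by $y_n>f_h(y')$, where $|\partial f_h|\le C$ and $f_h+C|y'|^2$ is convex.*

*Proof.* **The boundary of $\Omega$.** In the chart centred at $p$, geodesics satisfy $|\ddot\gamma|\le C|\dot\gamma|^2$. Fix $t_0\ll\theta$ and a ball $B(z,\theta t_0)\subset\Omega\cap B(p,t_0)$. Rotate the chart so that $z$ lies on the positive $y_n$-axis.

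A geodesic starting at $y\in\Omega$ with $|y|<c\theta t_0$, in a direction within $c\theta$ of $\partial_n$, enters $B(z,\theta t_0)$ while still minimizing. By convexity it lies in $\Omega$ until then. Hence $y+\mathcal C\subset\Omega$ for all such $y$, where $\mathcal C$ is a fixed truncated cone about $\partial_n$. It follows that, in a cylinder of definite size, $\Omega$ is the epigraph of a $C$-Lipschitz function $f_0$.

The geodesic midpoint of $y,\tilde y$ is within $C|y-\tilde y|^2$ of their coordinate midpoint. So convexity gives
$$f_0\bigl(\tfrac{y'+\tilde y'}2\bigr)\le\tfrac12\bigl(f_0(y')+f_0(\tilde y')\bigr)+C|y'-\tilde y'|^2.$$
Thus $f_0+C|y'|^2$ is convex.

**The function $\rho$.** We use Lieberman's regularized distance [Li]. Let $\varphi$ be a standard mollifier, and set $P(y',t)=\int f_0(y'-ctw)\varphi(w)\,dw$, with $c$ so small that $|\partial_tP|\le1/2$. For $t>0$ we have $|\partial^kP|\le Ct^{1-k}$ for $1\le k\le3$, and $\partial^2P\ge-C$ jointly in $(y',t)$.

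Define $\rho_p$ by $y_n=P(y',\rho_p)+\rho_p$. Then $\rho_p\asymp y_n-f_0(y')$ and $|\partial^k\rho_p|\le C\rho_p^{1-k}$. Moreover
$$(1+\partial_tP)\,\partial_\xi^2\rho_p=-\partial^2P\bigl((\xi',\partial_\xi\rho_p),(\xi',\partial_\xi\rho_p)\bigr)\le C|\xi|^2.$$

Put $\rho=\sum\zeta_p\rho_p+\sum\zeta_q$. Here the $\zeta$'s are standard nonnegative bump functions in their own charts, of definite size and with bounded overlap. They are chosen so that $\sum\zeta_p\ge1$ within distance $c$ of $\partial\Omega$, while the $\zeta_q$ vanish within distance $c/2$ of $\partial\Omega$ and $\sum\zeta_q\ge1$ beyond distance $c$. Each summand obeys the bounds (2), because in its own chart the Christoffel symbols are bounded and $\Delta=g^{ij}\partial_i\partial_j$.

**The level sets.** In the chart at $p$ we have $\partial^2\rho\le C$. So for a small fixed $t$,
$$ct\le\rho(y',y_n+t)\le\rho(y)+t\,\partial_n\rho(y)+Ct^2.$$
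This gives $\partial_n\rho\ge c$ on a smaller cylinder. Differentiating $\rho(y',f_h(y'))=h$ twice proves the remaining claims. ∎

By condition 3 and Lemma 1, $\overline\Omega$ is covered by $CV\ell^{-n}$ balls of radius $\ell$ whenever $\ell\le1$. Fix $0<h\le h_0$ and let $D=\{\rho>h\}$. This set has smooth boundary, with outer normal $\nu$. Write $d=\mathrm{dist}(\cdot,\partial D)$. The graph description gives
$$|\{\rho<t\}|+|D\cap\{d<t\}|\le CVt.\tag{3}$$
Fix $\ell_0=\ell_0(n,\theta)$, decreasing $h_0$ if necessary, so that every ball of radius $100\ell_0$ meeting $\partial D$ lies in one of the cylinders.

For $p\in\partial D$ and $\ell\le\ell_0$, let $\beta(p,\ell)$ be the infimum of those $\beta$ for which there is a smooth vector field $X$ satisfying, on $B(p,3\ell)$,
$$|X|\le10\ell,\qquad|\nabla X-\mathrm{Id}|\le\beta,\qquad|X\cdot\nu|\le\beta\ell\ \text{ on }\partial D.\tag{4}$$

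**Lemma 4.** *Let $\ell\le\ell'\le\ell_0$. An $\ell/4$-separated set $\{p_a\}\subset\partial D$ in a ball of radius $2\ell'$ has at most $C(\ell'/\ell)^{n-1}$ points, and*
$$\sum_a\beta(p_a,\ell)\le C(\ell'/\ell)^{n-2}.$$

*Proof.* The count follows from the graph description. Let $f=f_h+C|y'|^2$ be convex, and take $X=(y-y(p_a))^i\partial_i$. Writing $B'$ for balls in $\mathbb R^{n-1}$, we get
$$\beta(p_a,\ell)\le C\ell+C\operatorname*{osc}_{B'(p_a',4\ell)}\partial f\le C\ell+C\ell^{2-n}\int_{B'(p_a',8\ell)}\Delta_{y'}f.$$
For the second inequality, Poincaré's inequality gives an affine function $l$ with $\int|f-l|\le C\ell^2\int|\partial^2f|\le C\ell^2\int\Delta_{y'}f$ on the larger ball. On the smaller ball, the gradient of the convex function $f-l$ is at most $C\ell^{-n}\int|f-l|$.

Now sum over $a$. The balls have bounded overlap. By the divergence theorem, the integral of $\Delta_{y'}f\ge0$ over a ball of radius $12\ell'$ is at most $C(\ell')^{n-2}$. ∎

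## 3. The pointwise law

We use two standard facts.

The first is finite propagation speed. If $G$ is even and $\widehat G$ is integrable and supported in $[-\ell,\ell]$, then $G(\sqrt H)$ enlarges supports by at most $\ell$. If $G$ is also Schwartz, the kernel of $G(\sqrt H)$ at $(x,x)$ does not depend on the domain or the boundary condition, provided $x$ is at distance more than $\ell$ from the boundary.

The second is the bound
$$e(x,\mu)\le C(1+\mu)^n\qquad\text{at $\tfrac12$-regular points }x.\tag{5}$$
For any Dirichlet Laplacian, (5) follows from domain monotonicity of heat kernels, Lemma 1, and the Li–Yau bound $p_t(x,x)\le C/|B(x,\sqrt t)|$ for $t\le1$ [LY]. By finite propagation speed it also holds for the Neumann Laplacian if $B(x,1/2)\subset U$.

### Proof of Theorem D

We follow the resolvent method of Avakumović and Pleijel [Av, Pl]. Scale so that $R=1$, and let $\mu$ be large. Put $t=\mathrm{dist}(x,\cdot)$, and identify radial functions near $x$ with radial functions on $\mathbb R^n$.

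Let $u=\mu^n\varphi(\mu t)$, where $0\le\varphi\in C_c^\infty(0,1)$ and $\int_{\mathbb R^n}u=1$. Its Euclidean Fourier transform $a(\tau)=\int_{\mathbb R^n}u\cos(\tau y_1)\,dy$ satisfies $1/2\le a\le1$ and $|a'|\le1/\mu$ on $[0,\mu]$.

**Step 1.** We claim that for $\mu/2\le\tau\le\mu$,
$$\sum_{\mu_j<\tau}\langle u,\phi_j\rangle^2=\int_0^\tau a(\xi)^2\,d(L_n\xi^n)+O(\mu^{n-1}).\tag{6}$$
The sum and the integral are the spectral distribution functions of $u$ for $H$ and for $-\Delta_{\mathbb R^n}$. Let $m(z)=\int u\,(H-z)^{-1}u$, and let $m_0(z)$ be its Euclidean counterpart.

Let $\Gamma$ run vertically from $\tau^2+i\mu$ to $\tau^2+i\mu^2$, then anticlockwise along a circle about $0$, then vertically to $\tau^2-i\mu$. Pleijel's inequality states that
$$\Bigl|\sum_{\mu_j<\tau}\langle u,\phi_j\rangle^2+\frac1{2\pi i}\int_\Gamma m\,dz\Bigr|\le C\mu\,|m(\tau^2+i\mu)|,$$
and likewise for $m_0$. (It follows by integrating $|\arctan(1/\xi)-\xi/(1+\xi^2)|\le C/(1+\xi^2)$ against the rescaled spectral measure.)

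On $\Gamma$ write $z=k^2$ with $s=\mathrm{Im}\,k>0$. Then $|k|\asymp\mu$, $s\ge c$, and $\|(H-z)^{-1}\|\le C/(\mu s)$. On the vertical parts $|dz|\le C\mu\,|ds|$, and on the arc $s\asymp\mu$. By scaling and the asymptotics of Hankel functions, $v=(-\Delta_{\mathbb R^n}-z)^{-1}u$ satisfies
$$|v|+\mu^{-1}|v'|\le C\mu^{n-2}(1+\mu t)^{-(n-1)/2}e^{-st}.\tag{7}$$

Let $w=\zeta(t)v(t)$ on $M$, where $\zeta$ is a fixed cutoff equal to $1$ near $0$ and vanishing for $t\ge c_0$. Then $(H-z)w=u+E$, with
$$|E|\le C(|b|+t)(\mu/t)^{(n-1)/2}e^{-st}\,1_{t\le c_0}.$$
In particular $\|E\|^2\le C\mu^{n-1}/s$. The resolvent is symmetric for the bilinear pairing, so
$$m(z)=\int uw-\int wE+\int E\,(H-z)^{-1}E.$$
By Lemma 1 and (7), we obtain $|m_0|\le C\mu^{n-2}$ and
$$|m-m_0|\le C\mu^{n-2}\Bigl(\frac1\mu+\int_{S^{n-1}}\!\int_0^{c_0}(|b|+t)e^{-2st}\,dt\,d\omega+\frac1{s^2}\Bigr).$$
The bracket is bounded on $\Gamma$ and is $O(1/\mu)$ on the arc. Its integral over $c\le s\le C\mu$ is bounded, because $\int|b|\,dt/t\le C$. Thus $|m|\le C\mu^{n-2}$ and $\int_\Gamma|m-m_0||dz|\le C\mu^{n-1}$. This proves (6).

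**Step 2.** For $\mu_j\in[\mu/2,\mu)$, let $K_j$ solve
$$-K_j''-\frac{n-1}tK_j'-\mu_j^2K_j=u\quad(t>0),\qquad K_j=0\quad(t\ge1/\mu).$$
By scaling and the behaviour of Bessel functions at $0$, we have $|K_j'|\le Ct^{1-n}$. Green's formula in $\mathbb R^n$ against $\cos(\mu_jy_1)$ shows that $|S^{n-1}|\,t^{n-1}K_j'\to a(\mu_j)$ as $t\to0$. Green's formula on $M$ then gives
$$\langle u,\phi_j\rangle-a(\mu_j)\phi_j(x)=\int bK_j'\phi_j.$$
By Minkowski's inequality and (5), the $\ell^2$ norm in $j$ of the right side is at most
$$C\int_{t<1/\mu}t^{1-n}e(\cdot,\mu)^{1/2}\,d\mathrm{vol}\le C\mu^{n/2-1}.$$
Using (5) again, and then (6) with an integration by parts, we find
$$e(x,\mu)-e(x,\mu/2)=\sum_{\mu/2\le\mu_j<\mu}\frac{\langle u,\phi_j\rangle^2}{a(\mu_j)^2}+O(\mu^{n-1})=L_n(1-2^{-n})\mu^n+O(\mu^{n-1}).$$
Sum dyadically, using (5) for bounded $\mu$. ∎

Integrating over $x$ proves Theorem A for closed manifolds.

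### Proof of Theorem C

Scale so that $r_*=1$, and put $\delta=\mathrm{dist}(\cdot,\partial\Omega)$. By the rolling ball condition, $\delta$ is smooth on $\Omega\cap\{\delta<1\}$ and the inward normal geodesics minimize up to length $1$. The Riccati inequality therefore gives $\Delta\delta\ge-C$ for $\delta\le1/2$. So the area of each level set $\{\delta=t\}$ with $t\le1/4$ is at most $C$ times the area of any level set with $t\in[1/4,1/2]$. Hence $|\Omega\cap\{\delta<t\}|\le Ct|\Omega|$.

The Li–Yau bound also holds for the Neumann heat kernel of a manifold with convex boundary [LY]. Since $\Omega\cap B(x,t)$ contains a ball of radius $t/2$ for $t\le1$, we get $e(x,\mu)\le C(1+\mu)^n$ throughout $\Omega$, for both boundary conditions.

This settles the case $\mu\le1$. For $\mu>1$, use this bound where $\delta<1/\mu$, use Theorem D with $R=\min\{\delta(x),1\}$ elsewhere, and integrate. ∎

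## 4. The Dirichlet problem on $D$

In this section $H$ is the Dirichlet Laplacian of $D=\{\rho>h\}$, and $N_D$ is its counting function. Balls are intersected with $D$ in all integrals. **No constant depends on $h$.**

**Proposition 5.** *For $\mu\ge1/\ell_0$ we have $\bigl|N_D(\mu^2)-L_n|D|\mu^n\bigr|\le CV\mu^{n-1}$.*

Define
$$\Lambda=\sup_{p\in\overline D,\ 0<\ell\le\ell_0,\ \tau\ge0}(1+\ell\tau)^{1-n}\sum_{|\mu_j-\tau|\le1/\ell}\int_{B(p,\ell)}\phi_j^2.$$
On a compact manifold with smooth boundary, Dirichlet eigenfunctions satisfy $\sum_{|\mu_j-\tau|\le1}\phi_j(x)^2\le C_D(1+\tau)^{n-1}$ [So]. We use this only to know that $\Lambda<\infty$. In the interior, Theorem D gives
$$\sum_{|\mu_j-\tau|\le1/t}\phi_j(x)^2\le Ct^{-n}(1+t\tau)^{n-1}\qquad\text{if }t\le\min\{d(x),1\}.\tag{8}$$

### 4.1. Rellich estimates

For $u,v\in H^2\cap H^1_0(D)$ and a smooth vector field $X$, integration by parts gives
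$$-\int(\Delta u\,Xv+\Delta v\,Xu)=\int\bigl(\mathcal L_Xg-(\mathrm{div}X)g\bigr)(\nabla u,\nabla v)-\int_{\partial D}(X\cdot\nu)\,\partial_\nu u\,\partial_\nu v.\tag{9}$$
Take $u=v$ and $X=-\zeta^2\partial_n$ with a cutoff $\zeta$. By Lemma 3, $X\cdot\nu\ge c\zeta^2$. For $p\in\partial D$, $\ell\le\ell_0$ and $\lambda\ge0$ we obtain
$$\int_{\partial D\cap B(p,3\ell)}(\partial_\nu u)^2\le C\int_{B(p,6\ell)}\Bigl(\frac{|\nabla u|^2+\lambda u^2}{\ell}+|(\Delta+\lambda)u|\,|\nabla u|\Bigr).\tag{10}$$

Write $s=1/\ell$, $B=B(p,3\ell)$ and $\Sigma=\partial D\cap B$. By (10) and Caccioppoli's inequality,
$$\|\nabla\phi_j\|_B^2+\ell\|\partial_\nu\phi_j\|_\Sigma^2\le C(s+\mu_j)^2\|\phi_j\|^2_{B(p,9\ell)}.\tag{11}$$
Applying (10) to linear combinations of eigenfunctions in one window, and dualizing as in [BH], gives
$$\sum_{\tau\le\mu_k<\tau+s}\Bigl|\int_\Sigma f\,\partial_\nu\phi_k\Bigr|^2\le Cs(s+\tau)^2\|f\|_\Sigma^2.\tag{12}$$

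### 4.2. Cancellation from dilations

**Lemma 6.** *Let $\psi$ be a real Schwartz function with $\int\psi=0$ and $\mathrm{supp}\,\widehat\psi\subset[-1,1]$. Let $p\in\partial D$ and $1/\mu\le\ell\le\ell_0$. Let $\chi$ be supported in $B(p,\ell)$, with $|\chi|+\ell|\nabla\chi|\le C$. Then*
$$\Bigl|\sum_j\psi(\ell(\mu_j-\mu))\int\chi\phi_j^2\Bigr|\le C_\psi\Lambda\Bigl(\beta(p,\ell)+\frac1{\ell\mu}\Bigr)(\ell\mu)^{n-1}.$$

*Proof.* Constants here may depend on $\psi$. Put $w(\tau)=(1+\ell|\tau-\mu|)^{-n-2}$. Summing over windows of length $s=1/\ell$ gives
$$\sum_jw(\mu_j)(1+\ell\mu_j)^i\|\phi_j\|^2_{B(p,9\ell)}\le C\Lambda(\ell\mu)^{n-1+i},\qquad i=0,1.\tag{13}$$
Let $\Psi$ be the Schwartz primitive of $\psi$, and set $G(\tau)=\Psi(\ell(\tau-\mu))+\Psi(-\ell(\tau+\mu))$. Then $G$ is even. For $\tau\ge0$ we have $|G^{(i)}|\le C\ell^iw$ for $i\le2$, and
$$\tau G'(\tau)=\ell\mu\,\psi(\ell(\tau-\mu))+O(w(\tau)).\tag{14}$$

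Put
$$q_j(\tau)=\frac{G(\tau)-G(\mu_j)}{\tau^2-\mu_j^2},\qquad v_j=q_j(\sqrt H)(\chi\phi_j).$$
The function $q_j$ is even, entire of exponential type at most $\ell$, and $O(\tau^{-2})$ on the real line. By Paley–Wiener and finite propagation speed, $v_j\in H^2\cap H_0^1$ is supported in $\overline{B(p,2\ell)}$. Also
$$|q_j(\mu_k)|\le C\,\frac{w(\mu_j)+w(\mu_k)}{T_{jk}},\qquad T_{jk}=(s+\mu_j+\mu_k)(s+|\mu_j-\mu_k|).\tag{15}$$
This is immediate if $|\mu_j-\mu_k|\ge s$. Otherwise it follows from the mean value theorem, using $G'(0)=0$ when $\mu_j+\mu_k\le s$.

Take $\beta>\beta(p,\ell)$ and $X$ as in (4). On $B$, both $\sigma=\mathrm{div}X-n$ and $S=\mathcal L_Xg-(\mathrm{div}X)g-(2-n)g$ are $O(\beta)$. Apply (9) to $\phi_j$ and $v_j$, and substitute
$$\int\phi_jXv_j=-\int v_jX\phi_j-\int(n+\sigma)\phi_jv_j.$$
Since $2\mu_j^2q_j(\mu_j)=\mu_jG'(\mu_j)$, the result is
$$\bigl\langle(G(\sqrt H)-G(\mu_j))(\chi\phi_j),X\phi_j\bigr\rangle=\mu_jG'(\mu_j)\int\chi\phi_j^2+\sum_kq_j(\mu_k)\chi_{jk}E_{jk},\tag{16}$$
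where $\chi_{jk}=\int\chi\phi_j\phi_k$ and
$$E_{jk}=\int_BS(\nabla\phi_j,\nabla\phi_k)+\mu_j^2\int_B\sigma\phi_j\phi_k-\int_\Sigma(X\cdot\nu)\,\partial_\nu\phi_j\,\partial_\nu\phi_k.$$

We sum (16) over $j$. By Parseval's identity,
$$\sum_{j,k}G(\mu_k)\chi_{jk}\langle X^*\phi_k,\phi_j\rangle=\sum_kG(\mu_k)\langle\phi_k,X(\chi\phi_k)\rangle,$$
and the double series converges absolutely by Cauchy–Schwarz in $j$. So the left sides of (16) sum to $\sum_kG(\mu_k)\int(X\chi)\phi_k^2$. By (13) this is $O(\Lambda(\ell\mu)^{n-1})$.

For the error terms, put $Z_j^2=\sum_k(E_{jk}^2+E_{kj}^2)/T_{jk}^2$. The three parts of $E$ contribute as follows.

* The fields $\nabla\phi_k/\mu_k$ are orthonormal and $T_{jk}\ge s\mu_k$. So the first part contributes at most $C\beta^2\ell^2\|\nabla\phi_j\|_B^2$.
* We have $\max\{\mu_j,\mu_k\}^2/T_{jk}\le1+\ell\mu_j$. So the second contributes at most $C\beta^2(1+\ell\mu_j)^2\|\phi_j\|_B^2$.
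* By (12), summed over windows, the third contributes at most $C\ell\|(X\cdot\nu)\partial_\nu\phi_j\|_\Sigma^2\le C\beta^2\ell^3\|\partial_\nu\phi_j\|_\Sigma^2$.

By (11), $Z_j\le C\beta(1+\ell\mu_j)\|\phi_j\|_{B(p,9\ell)}$. Now (15), Cauchy–Schwarz and (13) give
$$\sum_{j,k}|q_j(\mu_k)\chi_{jk}E_{jk}|\le C\sum_jw(\mu_j)\|\chi\phi_j\|Z_j\le C\beta\Lambda(\ell\mu)^n.$$
Insert (14) and divide by $\ell\mu$. ∎

### 4.3. A uniform bound for spectral windows

**Lemma 7.** $\Lambda\le C$.

*Proof.* Let $1\ll K\ll L$ be constants to be chosen. Fix $p,\ell,\tau$ as in the definition of $\Lambda$, and for a set $A$ put
$$\mathfrak m(A)=\sum_{|\mu_j-\tau|\le1/\ell}\int_A\phi_j^2.$$
If $\ell\tau\le L^2$, then (5) gives $\mathfrak m(B(p,\ell))\le CL^2(1+\ell\tau)^{n-1}$.

Suppose $\ell\tau>L^2$, and put $t=\ell/L$, so that $t\tau>L$. By (8), the part of $B(p,\ell)$ where $d\ge t/4$ contributes at most $CL(\ell\tau)^{n-1}$. The rest is covered by balls $B(p_a,t/2)$, where the $p_a\in\partial D\cap B(p,2\ell)$ are $t/4$-separated. Choose cutoffs $0\le\chi_a\le1$ equal to $1$ on these balls and supported in $B(p_a,t)$.

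Fix an even Schwartz function $\alpha\ge0$ with $\int\alpha=1$, $\alpha>0$ on $[-1,1]$, and $\mathrm{supp}\,\widehat\alpha\subset[-\frac1{20},\frac1{20}]$. Then
$$\sum_j\alpha\bigl(t(\mu_j-\tau)/K\bigr)\int\chi_a\phi_j^2\le C(K+\Lambda)(t\tau)^{n-1}.$$
Indeed, where $d\ge t/K$ we use (8). The rest of $B(p_a,t)$ is covered by $CK^{n-1}$ balls of radius $t/K$, and each contributes at most $C\Lambda(t\tau/K)^{n-1}$.

Apply Lemma 6 at scale $t$ and frequency $\tau$, with $\psi(\xi)=\alpha(\xi)-K^{-1}\alpha(\xi/K)$. It gives
$$\mathfrak m(B(p_a,t/2))\le C\sum_j\alpha(t(\mu_j-\tau))\int\chi_a\phi_j^2\le\Bigl[C+\frac{C\Lambda}K+C_K\Lambda\Bigl(\beta(p_a,t)+\frac1L\Bigr)\Bigr](t\tau)^{n-1}.$$
Sum over $a$ using Lemma 4, and take the supremum over $p,\ell,\tau$. We obtain
$$\Lambda\le CL^2+\Bigl(\frac CK+\frac{C_K}L\Bigr)\Lambda.$$
Choose $K$ and then $L$ so that the last bracket is at most $1/2$. Since $\Lambda<\infty$, the lemma follows. ∎

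### 4.4. Proof of Proposition 5

Let $F(\xi)=\int_\xi^\infty\alpha$ and $\ell_i=2^{-i}\ell_0$. Choose $I$ with $1\le\ell_I\mu<2$. For $0\le i\le I$ put
$$e_i(x)=\sum_jF(\ell_i(\mu_j-\mu))\,\phi_j(x)^2.$$
By Lemma 7, $\#\{j:|\mu_j-\tau|\le1\}\le CV(1+\tau)^{n-1}$. Hence $N_D(\mu^2)=\int_De_0+O(V\mu^{n-1})$.

We claim that
$$e_i(x)=L_n\mu^n+O(\mu^{n-1}+\ell_i^{-2}\mu^{n-2})\qquad\text{if }d(x)\ge\ell_i/8.\tag{17}$$
Subtracting $F(\ell_i(\tau+\mu))$ from the multiplier $F(\ell_i(\tau-\mu))$ changes $e_i$ by $O(\ell_i^{-n})$, by (5). This is within the stated error. The new multiplier is even and Schwartz, with Fourier support in $[-\ell_i/20,\ell_i/20]$. By finite propagation speed we may therefore replace $D$ by the full ball $B(x,1)\subset M$.

For that ball, $e_i(x)=\int\alpha(\xi)\,e(x,\mu+\xi/\ell_i)\,d\xi$, and Theorem D applies with $R=1$. Expand $(\mu+\xi/\ell_i)_+^n$ in $\xi$. The linear term integrates to zero because $\alpha$ is even, and (17) follows.

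Let $\chi_i=\zeta(d/\ell_i)$, where $\zeta$ is a cutoff equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty)$. Then
$$e_0=(1-\chi_0)e_0+\sum_{i<I}(\chi_i-\chi_{i+1})e_{i+1}+\chi_Ie_I+\sum_{i<I}\chi_i(e_i-e_{i+1}).$$
The weights in the first three terms add up to $1$. By (17), (5) and (3), these terms integrate to $L_n|D|\mu^n$, with error at most
$$CV\Bigl(\sum_{i\le I}\ell_i(\mu^{n-1}+\ell_i^{-2}\mu^{n-2})+\ell_I\mu^n\Bigr)\le CV\mu^{n-1}.$$

For the last term, split $\chi_i$ by a partition of unity subordinate to balls $B(p_a,\ell_i)$, where $\{p_a\}$ is a maximal $\ell_i/4$-separated subset of $\partial D$. By Lemma 4 with $\ell'=\ell_0$, there are at most $CV\ell_i^{1-n}$ such points, and $\sum_a\beta(p_a,\ell_i)\le CV\ell_i^{2-n}$. The function $\psi(\xi)=F(\xi)-F(\xi/2)$ is odd and satisfies the hypotheses of Lemma 6. Hence
$$\Bigl|\int\chi_i(e_i-e_{i+1})\Bigr|\le CV\mu^{n-1}\Bigl(\ell_i+\frac1{\ell_i\mu}\Bigr).$$
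Both terms in the bracket have bounded sum over $0\le i<I$. ∎

## 5. The Neumann problem and the proof of Theorem A

Let $\Omega$ be $(1,\theta)$-admissible with nonempty boundary, and let $\mu\ge\mu_0(n,\theta)$ be large. Take $h=1/\mu$, so that $D=\{\rho>1/\mu\}$, and write $S_k=\{\rho<k/\mu\}$.

Let $0\le\omega\le1$ be a fixed smooth function of $\mu\rho$, equal to $1$ on $S_3$ and to $0$ outside $S_4$. Let $H_t=-\mathrm{div}((1-t\omega)\nabla)$ on $D$, with Dirichlet conditions.

**Lemma 8.** *There is $\varepsilon=\varepsilon(n,\theta)\in(0,1/2]$ with the following property. If $0\le t\le\varepsilon$, $H_tu=\lambda u$, $\|u\|=1$ and $\lambda\le2\mu^2$, then*
$$Y:=\int_{D\cap S_4}(|\nabla u|^2+\mu^2u^2)\le C\mu.$$

*Proof.* We have $\|\nabla u\|\le2\mu$ and
$$f:=(\Delta+\lambda)u=\frac{t(\nabla\omega\cdot\nabla u-\lambda\omega u)}{1-t\omega},\qquad\|f\|^2\le C\varepsilon^2\mu^2Y.$$
Summing (10) with $\ell=\ell_0$ over a cover of bounded overlap gives
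$$\|\partial_\nu u\|^2_{\partial D}\le C\mu^2+C\varepsilon\mu Y.\tag{18}$$
We will prove, with $C$ independent of $\varepsilon$, that
$$\mu^2Y\le C\bigl(\|f\|^2+\mu\|\partial_\nu u\|_{\partial D}^2+1\bigr).\tag{19}$$
Together these give $\mu^2Y\le C\mu^3+C\varepsilon\mu^2Y$, and the lemma follows for small $\varepsilon$.

To prove (19), let $A\ge1$ be a constant to be chosen, and put
$$\Phi=-\mu\rho-A\log(\mu\rho),\qquad\tau=\mu+A/\rho,\qquad v=e^\Phi u,\qquad W=e^\Phi/\rho.$$
On $D$ we have $e^\Phi\le1$ and $\mu\le\tau\le(1+A)\mu$. By (2), with $C$ independent of $A$,
$$\nabla\Phi=-\tau\nabla\rho,\qquad\mathrm{Hess}\,\Phi\ge A\rho^{-2}d\rho^2-C\tau g,\qquad|\nabla\Delta\Phi|\le C\tau\rho^{-2}.$$
Write
$$e^\Phi f=\bigl[\Delta v+(\lambda+|\nabla\Phi|^2)v\bigr]-\bigl[2\nabla\Phi\cdot\nabla v+(\Delta\Phi)v\bigr].$$
Take squared norms, keep only the cross term, and integrate by parts. This gives
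$$\tfrac12\|e^\Phi f\|^2+\int_{\partial D}\partial_\nu\Phi\,(\partial_\nu v)^2\ge\int_D\Bigl(2\,\mathrm{Hess}\,\Phi(\nabla v,\nabla v)+2\,\mathrm{Hess}\,\Phi(\nabla\Phi,\nabla\Phi)v^2+v\,\nabla\Delta\Phi\cdot\nabla v\Bigr).$$

Let $\delta=((1+A)\mu)^{-1/2}$. Where $\rho\le\delta$ we have $\tau\le\rho^{-2}$ and $|\nabla\rho|\ge c$. There the integrand on the right is at least
$$(cA-C)W^2\tau^2u^2-CW^2|\nabla u|^2.$$
Where $\rho>\delta$ we have $e^\Phi\le e^{-\mu\delta}$. So the same lower bound holds there up to an error whose integral is at most $C_A\mu^4e^{-2\mu\delta}$. This is at most $1$ when $\mu$ is large in terms of $A$.

Next, test $(\Delta+\lambda)u=f$ with $W^2u$. Since $|\nabla W|\le C\tau W$, $\lambda\le2\tau^2$ and $W\le\tau$, we get
$$\int W^2|\nabla u|^2\le C\int W^2\tau^2u^2+C\|f\|^2.$$
Fixing $A$ large, we conclude that
$$\int W^2(\tau^2u^2+|\nabla u|^2)\le C\bigl(\|f\|^2+\mu\|\partial_\nu u\|_{\partial D}^2+1\bigr).$$
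Since $W\ge c\mu$ on $D\cap S_4$, this proves (19). ∎

**Lemma 9.** *The Neumann counting function of $\Omega$ satisfies*
$$N^{\rm Neu}_\Omega(\mu^2)\le N_D(\mu^2+C\mu)+CV\mu^{n-1}.$$

*Proof.* We use the Poincaré inequality for convex domains [HKP, Proposition 2.1.2]: if $R\le1$ and $u$ has mean zero on $\Omega\cap B_R$, then
$$\int_{\Omega\cap B_R}u^2\le CR^2\int_{\Omega\cap B_{2R}}|\nabla u|^2.$$

Let $\eta$ be small. Cover $S_2$ by balls of radius $\eta/\mu$ centred at a maximal $\eta/\mu$-separated subset of $S_2$. By condition 3 and (3), there are at most $C\eta^{-n}V\mu^{n-1}$ of them. Their doubles have bounded overlap and meet $\Omega$ only inside $S_3$. If $u\in H^1(\Omega)$ has mean zero on the intersection of $\Omega$ with each ball, then
$$\mu\|u\|_{S_2}\le C\eta\|\nabla u\|_{S_3}.$$

Let $\chi=\min\{1,(\mu\rho-1)_+\}$. Then $\chi u\in H_0^1(D)$, and
$$\|\nabla(\chi u)\|_{S_3}\le(1+C\eta)\|\nabla u\|_{S_3},\qquad\mu^2\int(1-\chi^2)u^2\le C\eta^2\|\nabla u\|_{S_3}^2.$$
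Fix $\eta$ so that $(1-\varepsilon)(1+C\eta)^2+C\eta^2\le1$. For such $u$ it follows that
$$\int_D\bigl((1-\varepsilon\omega)|\nabla(\chi u)|^2-\mu^2(\chi u)^2\bigr)\le\int_\Omega\bigl(|\nabla u|^2-\mu^2u^2\bigr).$$
By the min-max principle, $H_\varepsilon$ has at least $N_\Omega^{\rm Neu}(\mu^2)-CV\mu^{n-1}$ eigenvalues below $\mu^2$.

The ordered eigenvalues $\lambda_k(t)$ of $H_t$ are continuous and piecewise analytic in $t$. Away from finitely many $t$, we have $\lambda_k'(t)=-\int\omega|\nabla u|^2$ for a normalized eigenfunction $u$. If $\lambda_k(\varepsilon)<\mu^2$, then $\lambda_k(t)\le\lambda_k(\varepsilon)/(1-\varepsilon)<2\mu^2$ on $[0,\varepsilon]$. Lemma 8 then gives $\lambda_k(0)<\mu^2+C\mu$. ∎

**Proof of Theorem A.** The closed case was proved in Section 3. Otherwise scale so that $r=1$. For $\mu\ge\mu_0$, the min-max principle and Lemma 9 give
$$N_D(\mu^2)\le N_\Omega^{\rm Dir}(\mu^2)\le N_\Omega^{\rm Neu}(\mu^2)\le N_D(\mu^2+C\mu)+CV\mu^{n-1}.$$
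By (3), $|\Omega\setminus D|\le CV/\mu$. So by Proposition 5 both ends equal $L_nV\mu^n+O(V\mu^{n-1})$. For $\mu<\mu_0$, monotonicity gives $N(\mu^2)\le N(\mu_0^2)\le CV$, which suffices. ∎

**Proof of Corollary B.** With $r=1$, Theorem A implies
$$L_nV(\mu-C)_+^n\le N(\mu^2)\le L_nV(\mu+C)^n.$$
Since $N(\lambda_k)\le k<N(\lambda_k+0)$, the first assertion follows. Theorem A also bounds the jump of $N$ at $\lambda_k$ by $CV(1+\sqrt{\lambda_k})^{n-1}$. By the first assertion, this is at most $C(V+V^{1/n}k^{1-1/n})$. ∎
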